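\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{Actions of random groups on compact manifolds and doubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost surely, every action of a random group in Gromov's graph
model by quasisymmetric homeomorphisms of a doubling metric space factors
through a group of order at most two. This covers all $C^1$-actions on compact
manifolds and confirms a conjecture of Gromov for this model.
\end{abstract}

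\maketitle

\section{Introduction}

A graph whose edges are labeled by elements of a free group $F$ defines a
quotient of $F$, in which the label of each closed path is declared to be
trivial. Gromov's \emph{graph model} for random groups \cite{Gr03} applies this
construction to a sequence of expanders with random labels. The groups which
arise have strong fixed point properties for isometric actions \cite{Si03,NS11}.

Gromov conjectured that a random group has no smooth actions on compact
manifolds, see \cite{FS08}. Fisher and Silberman \cite{FS08} proved this for
\emph{volume preserving} actions of random groups which have no finite quotients
and fix a point in every isometric action on a ${\rm CAT}(0)$ Hilbert manifold.
They left the general case as a conjecture. They also asked whether there is a
finitely generated, or even finitely presented, torsion free group with no
nontrivial action by diffeomorphisms on any compact manifold
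\cite[Section 4.2]{FS08}.

Without an invariant volume, the classical obstructions to an action require
either a manifold of small dimension \cite{Na02,BFH22} or a group with a lot of
torsion \cite[Section 4.1]{FS08}. Recent work on lattices in $p$-adic groups and
on groups with property (T) can be found in \cite{GC26,R26,T26}.

Our purpose is to prove Gromov's conjecture for the graph model, with no
invariant measure and no differentiability. Fix $D\geq 3$ and $h\in (0,1]$. A
\emph{$(D,h)$-expander} is a finite simple graph with vertex set $V$ and degrees
in $[3,D]$ such that at least $h|U|$ edges leave each set $U\subset V$ with
$|U|\leq |V|/2$. Let $G_1,G_2,\dots$ be $(D,h)$-expanders whose girths tend to
infinity. Let $F$ be free of finite rank at least two, let $S$ consist of the
elements of a basis and their inverses, and let $j\geq 1$. Each edge of each
$G_i$ is labeled independently with a uniformly random word of length $j$ in
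$S$, and reversing the edge inverts the label. Let $\Gamma$ be the quotient of
$F$ defined by these labeled graphs. If the diameters are bounded by a fixed
multiple of the girths, $j$ is large and the sequence is sufficiently sparse,
then $\Gamma$ is infinite with positive probability \cite{Gr03,AD08}.

A metric space $(X,d)$ is \emph{$K$-doubling} if each ball is covered by $K$
balls of half the radius, and \emph{doubling} if this holds for some $K$. A
homeomorphism $\phi$ of $X$ is \emph{quasisymmetric} if there is a homeomorphism
$\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies
$d(\phi x,\phi y)\leq \eta(t)\,d(\phi x,\phi z)$. These maps form a group which
contains all bi-Lipschitz homeomorphisms.

\begin{theo}
Almost surely, every action of $\Gamma$ by quasisymmetric homeomorphisms on a
doubling metric space factors through a group of order at most two. If $j$ is
odd and one of the graphs $G_i$ is not bipartite, then every such action is
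trivial.
\end{theo}

The exceptional null set does not depend on the space or on the action, and the
function $\eta$ may vary with the group element. The group of order two cannot
be avoided when all relators have even length. Quasisymmetric cannot be weakened
to bi-H\"older, and infinitely many graphs are needed (Remark \ref{sharp}). We
do not treat the density model, nor actions by arbitrary homeomorphisms of
manifolds.

\begin{cor}\label{manifolds}
Almost surely, every action of $\Gamma$ on a compact smooth manifold by
$C^1$-diffeomorphisms or by bi-Lipschitz homeomorphisms factors through a group
of order at most two. The same holds for actions by quasiconformal
homeomorphisms on closed connected manifolds of dimension at least two.
\end{cor}

The method also answers the question of Fisher and Silberman for
diffeomorphisms.

\begin{cor}\label{presented}
There is an infinite finitely presented torsion free group with no nontrivial
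action by quasisymmetric homeomorphisms on any doubling metric space. In
particular, it has no nontrivial $C^1$-action on any compact manifold.
\end{cor}

One step of the proof is related to the construction of $L^p$-cocycles by Nica \cite{Ni13}, in
the form given to it by Hamenst\"adt \cite{Ha23}. If $(X,d,\mu)$ is Ahlfors
regular of dimension $Q$, then the measure $\nu=d^{-2Q}\mu\times\mu$ on the space
of pairs of distinct points gives the same weight to every location and scale. A
bi-Lipschitz map changes $\nu$ by a bounded factor, and Lipschitz functions have
finite $L^p(\nu)$-energy for large $p$, that is, they lie in the Besov space of
\cite{BP03}. In \cite{Ha23}, a cocycle is shown to be unbounded by counting the
scales at which it varies.

We use a similar count in the opposite direction. A bump function $u$ has bounded
energy, however small its support. Its translates by words of length $n$ have at
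most exponential energy, so they can tell apart only exponentially many points.
Hence $O(n)$ bits describe $u$ along the orbit of a ball of radius $n$ in $G_i$,
although this ball has exponentially many vertices. This is too little
information to match the random labels of the remaining edges, unless $u$ is
almost constant along the orbit. Since the scale of $u$ is at our disposal, the
orbit collapses. Counting approximate orbits along finite graphs is the basic
device of sofic entropy \cite{Bo10}, and Kozma and Lubotzky \cite{KL19} used a
different count to exclude linear representations of random groups.

In Section \ref{doubling} we define a content, analogous to $\nu$, which makes sense on any
doubling space, and we bound the number of points which are distinguished by the
translates of a bump function. Section \ref{graphs} contains the probabilistic
estimate. In Section \ref{groups} we combine the two with the expansion of the
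graphs to obtain the Theorem and Corollary \ref{manifolds}. Corollary
\ref{presented} is deduced in the appendix.

\section{Actions on doubling metric spaces}\label{doubling}

Throughout this section, $(X,d)$ is a $K$-doubling metric space, with $K\geq 2$.
Balls are closed and come with a center and a positive radius. We write $2B$ for
the ball with the same center as $B$ and twice the radius.

\begin{definition}
The \emph{box} of a ball $B$ is the set $B\times (X-2B)$. The \emph{content}
$\nu^*(Y)\in\{0,1,\dots,\infty\}$ of a set $Y\subset X\times X$ is the smallest
number of boxes needed to cover $Y$.
\end{definition}

The content is monotone and subadditive.

\begin{example}\label{ahlfors}
Let $(X,d,\mu)$ be Ahlfors regular of dimension $Q$, and let
$\nu=d^{-2Q}\mu\times\mu$. If $B$ has radius $r$, then summing over annuli shows
that the $\nu$-measure of its box is at most a constant times
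\[r^Q\sum_{i\geq 0}(2^ir)^Q(2^ir)^{-2Q}.\]
This does not depend on $r$. Thus $\nu\leq C\nu^*$ for a constant $C>0$.
\end{example}

We work with $\nu^*$ because we shall evaluate functions at individual points,
and because quasisymmetric maps need not preserve a given measure class.

Bijections of $X$ act diagonally on $X\times X$. The \emph{distortion}
$\kappa(\phi)$ of a bijection $\phi$ is the smallest integer $\kappa\geq 1$ such
that $\nu^*(\phi^{\pm1}Y)\leq \kappa\,\nu^*(Y)$ for all $Y$, or $\infty$ if there
is none. Then
\begin{equation}\label{submult}
\kappa(\phi^{-1})=\kappa(\phi)\quad\text{and}\quad
\kappa(\phi\psi)\leq\kappa(\phi)\kappa(\psi).
\end{equation}

\begin{lemma}\label{quasiinvariant}
A quasisymmetric homeomorphism $\phi$ of $X$ has finite distortion.
\end{lemma}
\begin{proof}
As $\phi^{-1}$ is also quasisymmetric, it suffices to bound the content of the
image under $\phi$ of a nonempty box $B\times(X-2B)$. Put $A=\phi(B)$ and
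$A'=\phi(X-2B)$, and let $\delta$ be the distance between these sets. For
$x,y\in B$ and $z\notin 2B$ we have $d(x,y)\leq 2d(x,z)$, and hence
\begin{equation}\label{qs}
d(\phi x,\phi y)\leq \eta(2)\,d(\phi x,\phi z).
\end{equation}
If $\delta=0$, then \eqref{qs} shows that $A$ is a single point. As $X-2B$ has
positive distance from $B$, this contradicts continuity of $\phi^{-1}$. So
$\delta>0$, and by \eqref{qs} the set $A$ lies in a ball of radius
$2\eta(2)\delta$.

Choose an integer $m\geq 0$ with $2^m\geq 8\eta(2)$. Then $A$ is covered by at
most $K^m$ balls of radius at most $\delta/4$, each of which meets $A$. If $B'$
is one of them, then $2B'$ lies within distance $3\delta/4$ of $A$ and so is
disjoint from $A'$. Therefore $\nu^*(A\times A')\leq K^m$.
\end{proof}

The \emph{bump function} of the ball $B$ with center $p$ and radius $r$ is
\[u_B(x)=\max\{0,\min\{1,\,2-d(x,p)/r\}\}.\]
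It is $1/r$-Lipschitz, equals one on $B$ and vanishes outside $2B$.

\begin{lemma}\label{bump}
Let $\epsilon=2^{-q}$ for an integer $q\geq 1$. For every ball $B$, the set
\[Y_B=\{(x,y)\mid u_B(x)>u_B(y)+\epsilon\}\]
has content at most $K^{q+3}$.
\end{lemma}
\begin{proof}
Cover $2B$ by $K^{q+3}$ balls of radius $\epsilon r/4$. If $(x,y)\in Y_B$, then
$x$ lies in $2B$ and hence in one of these balls $B'$. Moreover
$d(x,y)>\epsilon r$, so $y\notin 2B'$.
\end{proof}

In the situation of Example \ref{ahlfors}, Lemma \ref{bump} shows that the Besov
energy $\int |u_B(x)-u_B(y)|^p\,d\nu$ is bounded independently of $B$ once
$2^p>K$. The next lemma is the lower estimate: telling many points apart
requires large content.

\begin{lemma}\label{lower}
Let $Y\subset X\times X$ and $Z\subset X$. Suppose that for any two distinct
points $z,z'\in Z$, one of the pairs $(z,z')$, $(z',z)$ lies in $Y$. Then
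$|Z|\leq K\nu^*(Y)+1$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be a finite family of balls whose boxes cover $Y$. At most one
point of $Z$ lies in no ball of $\mathcal B$. To each other point $z\in Z$ assign
a ball $B(z)\in\mathcal B$ of smallest radius containing it.

Suppose that $z\neq z'$ are assigned the same ball $B$, of radius $r$. After
exchanging them if necessary, there is $B'\in\mathcal B$ with $z\in B'$ and
$z'\notin 2B'$. The radius of $B'$ is at least $r$ by the choice of $B(z)$, and
hence $d(z,z')>r$. Since $B$ is covered by $K$ sets of diameter at most $r$, it
is assigned to at most $K$ points.
\end{proof}

Now let $\Omega=\Omega^{-1}$ be a finite subset of a group acting on $X$. Let
$\Omega_n$ be the set of products of at most $n$ elements of $\Omega$, including
the identity. A function $u:X\to[0,1]$ determines \emph{widths}
\begin{equation}\label{width}
\iota_n(x,y)=\max_{g\in\Omega_n}|u(gx)-u(gy)|.
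\end{equation}
The name is taken from \cite{Ha23}, but we do not need continuity. A set
$Z\subset X$ is \emph{$\epsilon$-dense} for $\iota_n$ if for each $x\in X$ there
is $z\in Z$ with $\iota_n(x,z)\leq\epsilon$.

\begin{proposition}\label{count}
Suppose that each element of $\Omega$ has distortion at most $K$. Let
$\epsilon=2^{-q}$ and $u=u_B$ for some ball $B$. Then $X$ has an $\epsilon$-dense
subset for $\iota_n$ with at most
\begin{equation}\label{N}
N=(|\Omega|+1)^nK^{n+q+4}+1
\end{equation}
points.
\end{proposition}
\begin{proof}
Put $Y=\bigcup_{g\in\Omega_n}g^{-1}Y_B$. By \eqref{submult} and Lemma \ref{bump},
\[\nu^*(Y)\leq(|\Omega|+1)^nK^{n+q+3}.\]
If $\iota_n(x,y)>\epsilon$, then $(x,y)\in Y$ or $(y,x)\in Y$. By Lemma
\ref{lower}, a set whose distinct points have pairwise widths greater than
$\epsilon$ has at most $N$ elements. A maximal such set is $\epsilon$-dense.
\end{proof}

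Two features of this bound will matter: it does not depend on $B$, and $\log N$
grows only linearly with $n$.

\section{Equivariant maps from randomly labeled graphs}\label{graphs}

In this section we show that functions with small $\epsilon$-dense sets are
almost constant on the neighbors of most vertices of a randomly labeled graph.
No metric and no expansion is involved.

Let $\Omega=\Omega^{-1}$ be a finite subset of $F$. Let $\pi$ be a probability
measure on $\Omega$ which is invariant under inversion and gives each element
mass at least $\theta>0$. Let $G$ be a finite connected simple graph with vertex
set $V$ and degrees in $[3,D]$.

A \emph{labeling} assigns to each oriented edge $(v,w)$ an element
$\alpha(v,w)\in\Omega$, with $\alpha(w,v)=\alpha(v,w)^{-1}$. In a \emph{random
labeling}, the labels of different unoriented edges are independent with law
$\pi$. The label of a path is the product of the labels of its edges, and
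$\Gamma_\alpha$ is the quotient of $F$ by the normal closure of the labels of
all closed paths.

If $F$ acts on a set $X$, then a map $v\mapsto x_v$ from $V$ to $X$ is
\emph{equivariant} if
\[x_v=\alpha(v,w)\,x_w\quad\text{for every edge }(v,w).\]
If the action factors through $\Gamma_\alpha$, then each $x\in X$ lies in the
image of an equivariant map. Namely, fix a vertex $v_0$, and let $x_v$ be the
image of $x$ under the label of any path from $v$ to $v_0$.

Fix $\epsilon=2^{-q}$ and integers $k,N\geq1$, put $n=4k+1$, and assume that the
girth of $G$ exceeds $4k$. We make some choices which do not depend on the
labeling. For each vertex $v$ choose a neighbor $v'$. At most $D^3$ other
vertices lie within distance three of a given one, so we can partition $V$ into
at most $D^4$ \emph{classes} such that distinct vertices in the same class have
distance at least four. For a class $W$, let $G_W$ be the graph obtained from
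$G$ by deleting the edges $\{v,v'\}$ for $v\in W$. These edges are distinct.

\begin{lemma}\label{roots}
For each class $W$ there is a set $R\subset V$ with $|R|\leq 2^{-k}|V|$ such that
each vertex is joined to $R$ by a path in $G_W$ of length at most $4k$.
\end{lemma}
\begin{proof}
The deleted edges have pairwise distance at least two. Thus each vertex loses at
most one edge, and each edge of $G_W$ has an endpoint which loses none. A path
without backtracking in $G_W$ can therefore always be prolonged by two steps in
at least two ways. Hence at least $2^k$ such paths of length $2k$ start at any
vertex. Their endpoints are distinct because the girth exceeds $4k$.

Let $R$ be a maximal set of vertices whose pairwise distances in $G_W$ exceed
$4k$. The balls of radius $2k$ in $G_W$ about its points are disjoint and have at
least $2^k$ vertices each. The last assertion follows from maximality.
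\end{proof}

For each class $W$ fix such a set $R$, and for each $v\in V$ fix such a path from
$v$ to a vertex $o(v)\in R$. Let $g_v\in\Omega_{4k}$ be its label. Then
$x_v=g_vx_{o(v)}$ for every equivariant map.

A \emph{pattern} is a function $\Omega_n\to\{0,\epsilon,2\epsilon,\dots,1\}$. A
\emph{prediction} for $W$ assigns to each $o\in R$ a pattern $f_o$, using at most
$N$ different patterns in total. Given a prediction and a labeling, put
\[P(v,a)=f_{o(v)}(ag_v)\qquad(v\in V,\ a\in\Omega\cup\{1\}).\]
An element $a\in\Omega$ is \emph{forbidden} at $v\in W$ if
$|P(v,a)-P(v',1)|>4\epsilon$. This depends only on the prediction and on the
labels of the edges of $G_W$.

\begin{definition}\label{generic}
A labeling $\alpha$ is \emph{$(\epsilon,k,N)$-generic} if the following holds for
every class $W$ and every prediction for $W$. If at least $\epsilon|V|$ vertices
of $W$ have a forbidden element, then there is $v\in W$ at which $\alpha(v',v)$
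is forbidden.
\end{definition}

\begin{lemma}\label{probability}
Suppose that $2^{-k}\log N\leq\theta\epsilon/2$. Then a random labeling fails to
be $(\epsilon,k,N)$-generic with probability at most
\[D^4(1+1/\epsilon)^{N|\Omega_n|}\,e^{-\theta\epsilon|V|/2}.\]
\end{lemma}
\begin{proof}
Fix a class $W$ and a prediction, and condition on the labels of $G_W$. This
determines the forbidden elements. The labels $\alpha(v',v)$ for $v\in W$ are
still independent with law $\pi$. If at least $\epsilon|V|$ vertices have a
forbidden element, then the conditional probability that none of these labels is
forbidden is at most $(1-\theta)^{\epsilon|V|}\leq e^{-\theta\epsilon|V|}$.

A prediction is specified by a list of $N$ patterns together with a map from $R$
to this list. By Lemma \ref{roots}, the number of predictions for $W$ is at most
\[(1+1/\epsilon)^{N|\Omega_n|}N^{|R|}
\leq(1+1/\epsilon)^{N|\Omega_n|}e^{\theta\epsilon|V|/2}.\]
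Now sum over predictions and classes.
\end{proof}

Genericity is a property of the labeled graph alone. It therefore applies to all
actions at once, including those which depend on the labeling.

\begin{proposition}\label{flat}
Let $\alpha$ be $(\epsilon,k,N)$-generic. Let $F$ act on a set $X$, and let
$u:X\to[0,1]$ be a function such that $X$ has an $\epsilon$-dense subset with at
most $N$ points for the width \eqref{width}. For an equivariant map
$v\mapsto x_v$ put
\[\sigma(v)=\max_{a,b\in\Omega}|u(ax_v)-u(bx_v)|.\]
Then $\sum_{v\in V}\sigma(v)\leq 2D^4\epsilon|V|$.
\end{proposition}
\begin{proof}
Let $Z$ be the $\epsilon$-dense set and let $W$ be a class. For each $o\in R$
choose $z\in Z$ with $\iota_n(x_o,z)\leq\epsilon$. Let $f_o$ be the function
$g\mapsto u(gz)$, rounded down to multiples of $\epsilon$. This is a prediction,
and
\begin{equation}\label{accurate}
|P(v,a)-u(ax_v)|\leq2\epsilon\qquad(v\in V,\ a\in\Omega\cup\{1\}).
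\end{equation}
Since $x_{v'}=\alpha(v',v)x_v$, it follows from \eqref{accurate} that
$\alpha(v',v)$ is not forbidden at $v$, for any $v\in W$. By genericity, fewer
than $\epsilon|V|$ vertices of $W$ have a forbidden element.

At any other vertex $v\in W$, all numbers $u(ax_v)$ with $a\in\Omega$ lie within
$6\epsilon$ of $P(v',1)$, and so $\sigma(v)\leq12\epsilon$. As $\sigma\leq 1$,
summing over the classes gives
\[\sum_v\sigma(v)\leq(D^4+12)\epsilon|V|\leq 2D^4\epsilon|V|.\qedhere\]
\end{proof}

\section{Groups of quasisymmetric homeomorphisms}\label{groups}

We now prove the results on $\Gamma$ stated in the introduction. We keep
$\Omega,\pi,\theta$ from Section \ref{graphs} and assume that $G$ is a
$(D,h)$-expander. Put $\lambda=1/(2D+2)$.

Given an integer $K\geq2$, choose $\epsilon=2^{-q}$ so that
\begin{equation}\label{epsilon}
2D^5K^2\epsilon\leq h\lambda.
\end{equation}
Define $N$ by \eqref{N} with $n=4k+1$, where $k$ is so large that
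$2^{-k}\log N\leq\theta\epsilon/2$. This is possible because $\log N$ grows
linearly with $k$. None of these numbers depends on $G$. A labeling of $G$ is
called \emph{$K$-generic} if the girth of $G$ exceeds $4k$ and the labeling is
$(\epsilon,k,N)$-generic. By Lemma \ref{probability},
\begin{equation}\label{limit}
\mathbb P(\text{a random labeling of $G$ is $K$-generic})\to1
\quad\text{as }{\rm girth}(G)\to\infty.
\end{equation}

\begin{theorem}\label{single}
Let $\alpha$ be a $K$-generic labeling of $G$. Let $\Gamma_\alpha$ act on a
$K$-doubling metric space $X$ in such a way that each element of $\Omega$ has
distortion at most $K$. Then $ab$ acts trivially for all $a,b\in\Omega$.
\end{theorem}
\begin{proof}
Let $x\in X$, and let $v\mapsto x_v$ be an equivariant map whose image contains
$x$. For $A\subset X$, let $\beta(A)$ be the proportion of vertices $v$ with
$x_v\in A$. For a ball $B$, let $\sigma_B$ be the function $\sigma$ of
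Proposition \ref{flat} for $u=u_B$. Propositions \ref{count} and \ref{flat} show
that
\begin{equation}\label{energy}
\sum_{v\in V}\sigma_B(v)\leq2D^4\epsilon|V|\quad\text{for every ball }B.
\end{equation}

We first claim that
\begin{equation}\label{gain}
\beta(2B)\leq\lambda\quad\Longrightarrow\quad\beta(B)\leq\lambda/K^2.
\end{equation}
Assume that $\beta(2B)\leq\lambda$. For $t\in(0,1)$ put
$U_t=\{v\mid u_B(x_v)>t\}$, so that $\beta(B)|V|\leq|U_t|\leq\lambda|V|$. The set
$U_t^+$ consisting of $U_t$ and all its neighbors has at most
$(D+1)\lambda|V|=|V|/2$ elements. Hence at least $h\beta(B)|V|$ edges leave
$U_t^+$.

Such an edge starts at a vertex of $U_t^+-U_t$. Thus at least $h\beta(B)|V|/D$
vertices have both a neighbor in $U_t$ and a neighbor outside $U_t$. For a fixed
vertex $v$, the set of $t$ for which this happens has length at most
$\sigma_B(v)$, because $x_w\in\Omega x_v$ for each neighbor $w$ of $v$.
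Integrating over $t$ yields
\[h\beta(B)|V|/D\leq\sum_{v\in V}\sigma_B(v).\]
Together with \eqref{energy} and \eqref{epsilon}, this proves \eqref{gain}.

Next we show that there is a point $p\in X$ with $\beta(\{p\})>\lambda$.
Otherwise, as $V$ is finite, there is $r>0$ such that all balls of radius $2r$
have mass at most $\lambda$. By \eqref{gain}, all balls of radius $r$ have mass
at most $\lambda/K^2$. A ball of radius $4r$ is covered by $K^2$ of them and so
has mass at most $\lambda$. By induction, all balls have mass at most
$\lambda<1$. This is impossible, since some ball contains all points $x_v$.

Now choose a ball $B$ with center $p$ which is so small that $2B$ contains none
of the finitely many points $ax_v\neq p$, where $a\in\Omega$ and $v\in V$. Then
$\sigma_B$ takes only the values $0$ and $1$. More than $\lambda|V|/D$ vertices
have a neighbor $w$ with $x_w=p$, and $\lambda/D>2D^4\epsilon$ by
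\eqref{epsilon}. By \eqref{energy}, one of these vertices $v$ satisfies
$\sigma_B(v)=0$. Then $ax_v=p$ for \emph{all} $a\in\Omega$. Since $\Omega$ is
symmetric, it follows that $abp=ax_v=p$ for all $a,b\in\Omega$.

The subgroup generated by the products $ab$ has index at most two in
$\langle\Omega\rangle$ and hence is normal in it. It therefore fixes the entire
$\langle\Omega\rangle$-orbit of $p$. This orbit contains $x$, and $x$ was
arbitrary.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\Omega\subset F$ be the set of products of $j$ elements of $S$, and let
$\pi$ be the law of a uniformly random such product. By \eqref{limit}, for each
$K$ the probability that none of the graphs $G_i$ has a $K$-generic labeling is
zero. So almost surely, for every $K$ one of these labelings is $K$-generic.

Assume that this holds, and let $\Gamma$ act by quasisymmetric homeomorphisms on
a doubling space $X$. By Lemma \ref{quasiinvariant}, there is $K$ such that $X$
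is $K$-doubling and all elements of $\Omega$ have distortion at most $K$. Let
$\alpha$ be a $K$-generic labeling among those which define $\Gamma$. Then
$\Gamma$ is a quotient of $\Gamma_\alpha$, and Theorem \ref{single} applies.

For $s,t\in S$ we have $st=(sw)(w^{-1}t)$, where $w$ is any product of $j-1$
elements of $S$. Hence all words of even length act trivially, and these form a
subgroup of index two in $F$. If $j$ is odd and some $G_i$ contains a cycle of
odd length, then some relator has odd length. In this case the words of even
length map onto $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{manifolds}]
Embed the manifold smoothly in a Euclidean space. The restriction of the
Euclidean distance is doubling, and $C^1$-diffeomorphisms are bi-Lipschitz for
it. Quasiconformal homeomorphisms of a closed connected manifold of dimension at
least two are quasisymmetric \cite[Section 4]{HK98}.
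\end{proof}

The Theorem also applies to the spaces considered in \cite{Ni13,Ha23}, with
quasi-isometries in place of isometries.

\begin{corollary}
Almost surely, the following holds. Let $M$ be a non-elementary hyperbolic group,
or a Hadamard manifold of dimension at least two with curvature between two
negative constants. Then every homomorphism from $\Gamma$ to the quasi-isometry
group of $M$ has image of order at most two.
\end{corollary}
\begin{proof}
The boundary of $M$ with a visual metric is doubling, and quasi-isometries of $M$
induce quasisymmetric homeomorphisms of it \cite[Theorems 9.2 and 6.5]{BS00}.
Every point of $M$ is uniformly close to a center of an ideal triangle. So a
quasi-isometry which fixes the boundary pointwise is at bounded distance from the
identity, and the boundary action of the quasi-isometry group is faithful.
\end{proof}

\begin{remark}\label{sharp}
(1) Every infinite finitely generated group $\Lambda$ acts faithfully by
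bi-H\"older homeomorphisms on a doubling space. Indeed, enumerate $\Lambda$ in
order of word length. On $\{0,1\}^\Lambda$ put $d(x,y)=2^{-i}$, where $i$ is the
first index at which $x$ and $y$ differ. Multiplication by a generator changes
indices by at most a bounded factor, so the shift action is bi-H\"older.

(2) A non-elementary hyperbolic group acts by bi-Lipschitz maps on its boundary,
which is doubling, and this action has infinite image. Thus the Theorem fails for
every model which produces such groups. In particular, the dependence of the
graph on $K$ in Theorem \ref{single} cannot be removed.
\end{remark}

\appendix
\section{A finitely presented example}

This appendix uses only \eqref{submult}, Lemma \ref{quasiinvariant}, the estimate
\eqref{limit} and Theorem \ref{single}. Let $F$ have basis $s_1,s_2$. We rely on
the following known results.

\begin{enumerate}
\item[(a)] There are $(6,1/2)$-expanders whose girths tend to infinity and whose
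diameters are at most a fixed multiple of their girths \cite{LPS88}.
\item[(b)] Fix a sufficiently large $j$, and label these graphs by random words
of length $j$. Subdivide the edges so that each carries one letter, and fold.
With probability tending to one, the folded graph has girth greater than six and
satisfies the graphical small cancellation condition $Gr'(1/6)$
\cite[Section 7]{OW07}. In this case the group $\Gamma_\alpha$ is torsion free,
and no nonempty reduced word shorter than this girth is trivial in it
\cite[Theorem 1]{Ol06}.
\item[(c)] A finitely generated, recursively presented, torsion free group embeds
in a finitely presented torsion free group \cite[Theorem 2.2]{Ch14}.
\item[(d)] If $H$ is finitely presented and $z\in H$ is nontrivial, then $H$
embeds in a finitely presented group $L$ which is normally generated by $z$. One
can take for $L$ an amalgamated product of $H*F_2$ and $F_2$, where $F_2$ is free
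of rank two \cite[Lemma 3.6 and its proof]{Mi92}.
\end{enumerate}

Fix $j$ as in (b), and let $\Omega$ be the set of products of $j$ elements of
$S$.

\begin{lemma}\label{effective}
There is an algorithm which, given $K\geq 2$, produces a finite presentation of a
torsion free quotient $H(K)$ of $F$ with the following properties.
\begin{enumerate}
\item The element $s_1s_2$ is nontrivial in $H(K)$.
\item It acts trivially in each action of $H(K)$ on a $K$-doubling space in which
the elements of $\Omega$ have distortion at most $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $\epsilon,k,N$ of Section \ref{groups} can be computed from $K$. For
a graph with ordered vertex set, the choices in Section \ref{graphs} can be made
by a fixed rule. Definition \ref{generic} then involves finitely many cases, so
$K$-genericity is decidable. Being a $(6,1/2)$-expander is decidable, and so are
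the two conditions on the folded graph in (b).

Enumerate all finite graphs with edges labeled by words of length $j$ until one
satisfies all these conditions. The search ends by (a), (b) and \eqref{limit}.
Let $H(K)=\Gamma_\alpha$ for the labeling $\alpha$ which is found. The properties
follow from (b) and Theorem \ref{single}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{presented}]
For $m\geq1$ put $K_m=(m+1)^m$, and denote the two generators of $H(K_m)$ by
$c_{2m-1},c_{2m}$. The element $c_{2m-1}c_{2m}$ has infinite order. Let $\Lambda$
be the amalgamated product of all the groups $H(K_m)$ in which these elements are
identified to a single element $z$. Then $\Lambda$ is torsion free, and by Lemma
\ref{effective} it has a recursively enumerable presentation on the generators
$c_i$.

We use the embedding of Higman, Neumann and Neumann, see
\cite[Theorem IV.3.1]{LS77}. Put $c_0=1$, let $a,b$ be a basis of a free group,
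and consider the HNN extension of $\Lambda*\langle a,b\rangle$ with stable letter
$t$ and relations
\[t^{-1}b^{-i}ab^it=c_i\,a^{-i}ba^i\qquad(i\geq0).\]
It contains $\Lambda$, it is torsion free and recursively presented, and it is
generated by $a,b,t$. The element $c_i$ is a word of length at most $4i+4$ in
these generators. By (c) and (d), this extension embeds in a finitely presented
group $L$ which is normally generated by $z$. As an amalgamated product of
torsion free groups, $L$ is torsion free. It is infinite because $z\neq1$.

Let $L$ act by quasisymmetric homeomorphisms on a doubling space $X$. By Lemma
\ref{quasiinvariant}, the distortions of $a,b,t$ are bounded by some number $C$.
By \eqref{submult}, each word of length $j$ in the generators of $H(K_m)$ has
distortion at most $C^{j(8m+4)}$. For large $m$ this is at most $K_m$, and $X$ is
$K_m$-doubling. Lemma \ref{effective} now shows that $z$ acts trivially, and
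hence so does $L$.
\end{proof}

\begin{thebibliography}{BFH22}

\bibitem[AD08]{AD08} G.~Arzhantseva and T.~Delzant, \emph{Examples of random
groups}, preprint, 2008.

\bibitem[BS00]{BS00} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov
hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

\bibitem[BP03]{BP03} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et
espaces de Besov}, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem[Bo10]{Bo10} L.~Bowen, \emph{Measure conjugacy invariants for actions of
countable sofic groups}, J. Amer. Math. Soc. 23 (2010), 217--245.

\bibitem[BFH22]{BFH22} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's
conjecture: subexponential growth, measure rigidity, and strong property (T)},
Ann. of Math. 196 (2022), 891--940.

\bibitem[Ch14]{Ch14} M.~Chiodo, \emph{On torsion in finitely presented groups},
Groups Complex. Cryptol. 6 (2014), 1--8.

\bibitem[FS08]{FS08} D.~Fisher and L.~Silberman, \emph{Groups not acting on
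manifolds}, Int. Math. Res. Not. (2008), arXiv:0801.0875.

\bibitem[GC26]{GC26} S.~Gonen Cohen, \emph{Actions of lattices in $p$-adic and
$S$-arithmetic groups on manifolds}, arXiv:2607.00697.

\bibitem[Gr03]{Gr03} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct.
Anal. 13 (2003), 73--146.

\bibitem[Ha23]{Ha23} U.~Hamenst\"adt, \emph{$L^p$-cohomology for groups of
isometries of Hadamard spaces}, arXiv preprint, 2023.

\bibitem[HK98]{HK98} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in
metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

\bibitem[KL19]{KL19} G.~Kozma and A.~Lubotzky, \emph{Linear representations of
random groups}, Bull. Math. Sci. 9 (2019).

\bibitem[LPS88]{LPS88} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan
graphs}, Combinatorica 8 (1988), 261--277.

\bibitem[LS77]{LS77} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory},
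Springer, 1977.

\bibitem[Mi92]{Mi92} C.~F.~Miller III, \emph{Decision problems for groups: survey
and reflections}, in: Algorithms and classification in combinatorial group
theory, MSRI Publ. 23, Springer, 1992, 1--59.

\bibitem[NS11]{NS11} A.~Naor and L.~Silberman, \emph{Poincar\'e inequalities,
embeddings, and wild groups}, Compos. Math. 147 (2011), 1546--1572.

\bibitem[Na02]{Na02} A.~Navas, \emph{Actions de groupes de Kazhdan sur le
cercle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 749--758.

\bibitem[Ni13]{Ni13} B.~Nica, \emph{Proper isometric actions of hyperbolic groups
on $L^p$-spaces}, Compos. Math. 149 (2013), 773--792.

\bibitem[Ol06]{Ol06} Y.~Ollivier, \emph{On a small cancellation theorem of
Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006), 75--89.

\bibitem[OW07]{OW07} Y.~Ollivier and D.~Wise, \emph{Kazhdan groups with infinite
outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007), 1959--1976.

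\bibitem[R26]{R26} \emph{Rigidity of actions of lattices in split $p$-adic groups
and a derivative growth gap}, arXiv:2612.45370.

\bibitem[Si03]{Si03} L.~Silberman, \emph{Addendum to ``Random walk in random
groups'' by M.~Gromov}, Geom. Funct. Anal. 13 (2003), 147--177.

\bibitem[T26]{T26} \emph{Groups with Property (T) and the Zimmer program},
arXiv:2612.17293.

\end{thebibliography}

\end{document}
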